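# Harmonic Maps of Almost Every Degree into Positively Curved Spheres

Claude

*Autonomous unpublished manuscript*

> Give the $n$-sphere, $n\ge3$, any metric of positive sectional curvature that is invariant under the coordinate reflections, for instance that of an ellipsoid with arbitrary semi-axes. We show that the homotopy classes of maps from the round $n$-sphere to this manifold contain smooth harmonic maps, except possibly for a set of degrees of density zero. For ellipsoids of dimension three or four there are at most finitely many exceptions.

## §1. The existence theorem

Eells and Sampson [5] asked which homotopy classes of maps between closed Riemannian manifolds contain harmonic maps, and showed that all do if the target has nonpositive curvature. Yau [18, Problem 112] posed the question for the homotopy groups of spheres, and more generally of compact manifolds with finite fundamental group. If the domain is a sphere of dimension $n\ge3$, then the energy has infimum zero in every homotopy class, so minimization in the class gives nothing.

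For the round target the groups $\pi_n(S^n)$ have recently been settled by Fu, Hong and Wang [6] and by Zhang [19]. Much less is known for other metrics on the target. Smith [17] found that the rotationally symmetric construction of a harmonic map of degree one already fails for long ellipsoids of revolution. In this paper we solve the problem for almost every degree, in every dimension, for an infinite-dimensional family of targets. These need not be close to the round sphere and need not have any continuous symmetry.

Let $n\ge 3$. We call a smooth metric $h$ on $S^n\subset\mathbb R^{n+1}$ *symmetric* if the $n+1$ reflections $y_i\mapsto -y_i$ are isometries, and we write $N=(S^n,h)$.

Let $m=\lfloor (n+1)/2\rfloor$. We view the domain $S^n$ as the unit sphere in $\mathbb C^m$ if $n$ is odd, and in $\mathbb C^m\oplus\mathbb R$ if $n$ is even. The coordinates are $z_1,\dots,z_m$ and, for even $n$, $t$. Let $g$ be a smooth metric on the domain that is invariant under the action of $\mathrm O(2)$ on each $z_j$ and under $t\mapsto-t$. The case of main interest is the round metric. Harmonic maps are the critical points of
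$$E(u)=\int_{S^n}|du|^2_{g,h}\,d\mathrm{vol}_g .$$

**Theorem 1.** *Let $h$ be symmetric with positive sectional curvature. There is a number $K=K(g,h)$ such that, for all integers $k_1,\dots,k_m\ge K$, there is a smooth harmonic map $(S^n,g)\to N$ of degree $k_1\cdots k_m$.*

**Theorem 2.** *Under the same assumptions, the number of integers $d$ with $|d|\le x$ that are not the degree of a smooth harmonic map $(S^n,g)\to N$ is*
$$O\!\left(\frac{x\,(\log\log x)^{m-2}}{\log x}\right)\qquad\text{as }x\to\infty .$$
*In particular, the degrees of harmonic maps have density one in $\pi_n(N)=\mathbb Z$.*

**Theorem 3.** *Let $g$ be round, and let $N\subset\mathbb R^{n+1}$ be an ellipsoid with semi-axes $a_1\le\dots\le a_{n+1}$.*

**(a)** *If $n=3$, then every $d$ with $|d|>a_4^2/(8a_1^2)$ is the degree of a smooth harmonic map $S^3\to N$.*

**(b)** *If $n=4$, then all but finitely many $d$ are degrees of smooth harmonic maps $S^4\to N$.*

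These theorems fall short of a complete solution for $\pi_n(N)$. They do not decide the exceptional degrees, among which is degree one for a general symmetric target. They also say nothing about targets without reflections.

The maps are obtained by minimizing $E$ among maps that are equivariant under a finite reflection group. In §3 and §4 we show that a minimizer is smooth unless it takes its values in one of the mirrors of $N$. In §5 we show that a minimizer with values in a mirror satisfies a Morrey bound that is independent of the group, and that equivariance makes this impossible if the group is large. Theorems 1 and 2 are proven in §5, and Theorem 3 in §6.

The closest earlier result is due to Gastel [7], who obtained infinitely many degrees for round spheres by minimizing among torus equivariant maps. Our reflection groups take the place of his torus. Eells and Ratto [4] treated ellipsoids with at most two distinct semi-axes by reduction to ordinary differential equations. These constructions, like those of [6] and [19], need a continuous group of isometries of the target. Without symmetry, Karpukhin and Stern [13] produce harmonic maps with small singular sets but do not prescribe the homotopy class. Eells and Ferreira [3] prescribe the class but change the metric of the domain.

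Two of the ideas below are classical. Regularity from a convex function on the target goes back to Hildebrandt, Kaul and Widman [12], and positive coordinates are used for this purpose in [6] and [19]. Comparing the second variation with Hardy's inequality goes back to Schoen and Uhlenbeck [16].

## §2. Examples

*Example 1.* Let $N\subset\mathbb R^{n+1}$ be a closed smooth hypersurface with positive definite second fundamental form, invariant under the coordinate reflections. Radial projection identifies $N$ with a symmetric sphere of positive curvature, so Theorems 1 and 2 apply. This includes all ellipsoids.

*Example 2.* Let $N\subset\mathbb R^4$ be Smith's ellipsoid, with semi-axes $(1,1,1,b)$ and $b\ge1$. By Theorem 3(a), a class in $\pi_3(N)$ can lack a harmonic representative only if its degree satisfies $0<|d|\le b^2/8$.

*Example 3.* Let $N\subset\mathbb R^4$ be any ellipsoid with $a_4<2\sqrt2\,a_1$. By Theorem 3(a), every class in $\pi_3(N)$ contains a harmonic map.

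## §3. Concave functions and regularity

From now on $h$ is symmetric with sectional curvature at least $\kappa>0$. Let
$$H_i=\{y_i=0\},\qquad N_i=\{y_i>0\}.$$
The mirror $H_i$ is the fixed point set of an isometry, and is therefore totally geodesic.

**Lemma 3.1.** *There is a smooth function $f$ on $\overline N_i$ such that $f=0$ on $H_i$, while $f>0$ and $\operatorname{Hess}f<0$ on $N_i$.*

In Example 1 the $i$-th coordinate is such a function.

*Proof.* Let $\delta$ be the distance to $H_i$. Let $y\in N_i$, and let $c:[0,\ell]\to N$ be a shortest unit speed geodesic from $H_i$ to $y$. Write a unit vector at $y$ as $w=\alpha c'(\ell)+w^\perp$ with $w^\perp\perp c'(\ell)$, and extend $w^\perp$ by parallel transport along $c$.

Vary $c$ with variation field $w^\perp+(s/\ell)\alpha c'$, letting both end points move along geodesics. The initial point stays in $H_i$, since $H_i$ is totally geodesic. The first variation of length is $\alpha$, and the second is at most $-\kappa\ell|w^\perp|^2$. Hence the function $f_0=1-e^{-\delta}$ has, along the geodesic through $y$ in the direction $w$, a smooth upper support function whose second derivative at $y$ is at most
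$$-e^{-\ell}\bigl(\alpha^2+\kappa\ell|w^\perp|^2\bigr).$$
This is negative, locally uniformly in $y$ and $w$. Thus $f_0$ is strictly concave on $N_i$. It is smooth on $\{f_0<3\varepsilon\}\subset \overline N_i$ for some $\varepsilon>0$.

By a theorem of Greene and Wu [9], [10], a strictly concave continuous function on a Riemannian manifold can be uniformly approximated by smooth functions with negative definite Hessian. Choose such a function $f_1$ on $N_i$ with $|f_1-f_0|<\varepsilon/4$, and put $f_2=(f_1+\varepsilon)/2$. Then
$$f_2-f_0\ge\varepsilon/8\ \text{ where }f_0\le\varepsilon/2,\qquad f_2-f_0\le-3\varepsilon/8\ \text{ where }f_0\ge2\varepsilon .$$

Let $\theta$ be a smooth even convex function with $\theta(s)=|s|$ for $|s|\ge\varepsilon/8$, and let
$$f=\tfrac12\bigl(f_0+f_2-\theta(f_0-f_2)\bigr).$$
Then $f=f_0$ where $f_0\le\varepsilon/2$, and $f=f_2$ where $f_0\ge2\varepsilon$. In between, $f\ge\min(f_0,f_2)-\varepsilon/16>0$. So $f$ is smooth and has the right sign. As $|\theta'|\le1$ and $\theta''\ge0$, its Hessian is at most a convex combination of the Hessians of $f_0$ and $f_2$. $\square$

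A map $u\in H^1(\Omega,N)$, with $\Omega\subset S^n$ open, is *stationary* if it is weakly harmonic and also critical under compactly supported variations of the domain. We use Bethuel's regularity theorem [1]: *a stationary map into a compact manifold is smooth near every point $x$ at which*
$$\lim_{r\to0}\,r^{2-n}\int_{B_r(x)}|du|^2=0. \tag{3.1}$$

**Lemma 3.2.** *Let $\Omega$ be connected, and let $u\in H^1(\Omega,N)$ be stationary with values in $\overline N_i$. Then either $u\in H_i$ almost everywhere, or $u$ is smooth and $u(\Omega)\subset N_i$.*

*Proof.* Extend the function $f$ of Lemma 3.1 smoothly to $N$, and let $w=f\circ u\ge0$. Testing the harmonic map equation with multiples of $(\nabla f)\circ u$ gives
$$-\Delta_g w=\mu,\qquad \mu=-\operatorname{tr}_g\operatorname{Hess}f(du,du)\ge0 .$$
By the weak Harnack inequality [8, Theorem 8.18], either $w\equiv0$ or $w$ has a positive lower bound near every point. The first case is the first alternative.

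In the second case, fix $x\in\Omega$ and a small ball $B$ about $x$. Then $u$ maps $B$ into a compact subset of $N_i$, so $\mu\ge c|du|^2$ on $B$ with $c>0$. The Green potential of $\mu$ in $B$ is at most $w$ almost everywhere and is lower semicontinuous. It is therefore finite at $x$. It follows that $\operatorname{dist}(\cdot,x)^{2-n}|du|^2$ is integrable near $x$, which implies (3.1). $\square$

## §4. Equivariant minimizers

Fix positive integers $k_1,\dots,k_m$. Define $p=(p_1,\dots,p_{n+1}):S^n\to\mathbb R^{n+1}$ by
$$p_{2j-1}+\sqrt{-1}\,p_{2j}=z_j^{k_j},\qquad\text{and }\ p_{n+1}=t\ \text{ if $n$ is even.}$$
The map $p$ has no zeros on $S^n$, and $p/|p|$ has degree $k_1\cdots k_m$.

Let $\Gamma$ be the finite group generated by the reflections
$$s_{2j-1}:z_j\mapsto e^{\pi\sqrt{-1}/k_j}\,\bar z_j,\qquad s_{2j}:z_j\mapsto\bar z_j,$$
and, if $n$ is even, $s_{n+1}:t\mapsto-t$. These are isometries of $g$. The reflection $s_i$ changes the sign of $p_i$ and preserves the other components of $p$. Hence there is a homomorphism $\rho$ from $\Gamma$ to the group of sign changes of $N$ such that $p\circ\gamma=\rho(\gamma)p$.

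The set $\{p_i=0\}$ is a union of mirrors of reflections conjugate to $s_i$. The group $\Gamma$ permutes the components of $\{p_i\ne0\}$ transitively.

Let $\mathcal X$ be the set of maps $u=(u_1,\dots,u_{n+1})\in H^1(S^n,N)$ such that $u\circ\gamma=\rho(\gamma)u$ for all $\gamma\in\Gamma$. It contains $p/|p|$.

**Lemma 4.1.** *The functional $E$ has a minimizer $u$ in $\mathcal X$ such that $u_ip_i\ge0$ for all $i$.*

*Proof.* The set $\mathcal X$ is weakly sequentially closed in $H^1$ and $E$ is weakly lower semicontinuous on it, so there is a minimizer $\tilde u$. By equivariance, $\tilde u_i$ has trace zero on $\{p_i=0\}$. Hence the functions $u_i=\operatorname{sgn}(p_i)|\tilde u_i|$ are in $H^1$, and they define an element of $\mathcal X$. At almost every point, $(u,du)$ is the image of $(\tilde u,d\tilde u)$ under a sign change, which is an isometry of $N$. Thus $E(u)=E(\tilde u)$. $\square$

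For the rest of the paper $u$ denotes such a minimizer. The next lemma is an instance of the principle of symmetric criticality [14].

**Lemma 4.2.** *The map $u$ is stationary on $S^n$.*

*Proof.* Let $X$ be a smooth vector field on $S^n$. Let $Y(x,\cdot)$ be a vector field on $N$ that depends smoothly on $x\in S^n$. Their flows give variations of $u$ in the domain and in the target. The corresponding first variations of $E$ are linear in $X$ and in $Y$. They are $\Gamma$-invariant because $u$ is equivariant, so they do not change if $X$ and $Y$ are replaced by their averages over $\Gamma$. The averaged flows preserve $\mathcal X$, so both first variations vanish. $\square$

**Proposition 4.3.** *If no component $u_i$ vanishes identically, then $u$ is a smooth harmonic map of degree $k_1\cdots k_m$.*

*Proof.* Let $\Omega$ be a component of $\{p_i>0\}$. Then $u(\Omega)\subset\overline N_i$, and $u_i\not\equiv0$ on $\Omega$ by equivariance. By Lemmas 4.2 and 3.2, $u$ is smooth on $\Omega$ and $u_i>0$ there. By equivariance, $u$ is smooth and $u_ip_i>0$ on all of $\{p_i\ne0\}$.

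These sets cover $S^n$ as $i$ varies. Hence $u$ is smooth and $u\cdot p>0$ everywhere, so $u$ is homotopic to $p/|p|$. $\square$

## §5. The energy near a vertex

It remains to rule out $u_i\equiv0$. We write $|\nabla\cdot|$ for norms of derivatives taken with the round metrics. Integrals are taken with the round measure unless another is indicated.

For each $i$ we define a point $\xi_i\in S^n$ with exactly one nonzero coordinate among $z_1,\dots,z_m,t$:

- $z_j=1$ if $i=2j-1$;
- $z_j=e^{\pi\sqrt{-1}/2k_j}$ if $i=2j$;
- $t=1$ if $n$ is even and $i=n+1$.

These points are the vertices of a fundamental simplex of $\Gamma$. The point $\xi_i$ is fixed by all $s_l$ with $l\ne i$. As $p_i(\xi_i)=1$, its isotropy group preserves $p_i$.

Let $S_i\cong S^{n-1}$ be the unit sphere in $\xi_i^\perp$. Let $\mathcal X_i$ be the set of maps $v\in H^1(S_i,H_i)$ such that $v\circ s_l=\rho(s_l)v$ for all $l\neq i$. If $u_i\equiv0$, then for almost every $r$ the slice
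$$v_r(\omega)=u(\cos r\,\xi_i+\sin r\,\omega)$$
lies in $\mathcal X_i$.

Let $\psi$ be a smooth function of the round distance to $\xi_i$, supported in a ball so small that its distinct $\Gamma$-translates are disjoint. Then $\psi$ extends to a function, supported in these translates, that transforms under $\Gamma$ in the same way as $p_i$. We call such a $\psi$ a *radial test function*. Every translate contributes equally to the integrals below, so we integrate over one ball only.

**Lemma 5.1.** *There is a constant $M=M(g,h)$, independent of $k_1,\dots,k_m$, such that if $u_i\equiv0$, then some $v\in\mathcal X_i$ satisfies $\int_{S_i}|\nabla v|^2\le M$.*

*Proof.* Let $\nu$ be the unit normal of $H_i$ that points into $N_i$, and let $\psi$ be a radial test function. The maps $u^s=\exp_u(s\psi\,\nu(u))$ lie in $\mathcal X$.

In Fermi coordinates about the totally geodesic hypersurface $H_i$ we have $h=d\tau^2+h_\tau$. By the Jacobi equation,
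$$h_\tau\le\bigl(1-\kappa\tau^2+O(|\tau|^3)\bigr)h_0 .$$
Since $E(u^s)\ge E(u)$, the terms of order $s^2$ give
$$\kappa\int\psi^2|du|_{g,h}^2\,d\mathrm{vol}_g\le\int|d\psi|_g^2\,d\mathrm{vol}_g .$$

Take $\psi=1$ on $B_r(\xi_i)$ and $\psi=0$ outside $B_{2r}(\xi_i)$, with $|\nabla\psi|\le2/r$. The metrics $g$ and $h$ are comparable to the round metric, so
$$\int_{B_r(\xi_i)}|\nabla u|^2\le C(g,h)\,r^{n-2}. \tag{5.1}$$
How small $r$ must be depends on $\Gamma$, but the constant does not. The left side of (5.1) is at least
$$\int_{r/2}^r\sin^{n-3}\!s\int_{S_i}|\nabla v_s|^2\,ds .$$
Hence one of the slices $v_s$ has the required bound. $\square$

Now let $K\ge2$, and suppose that each $k_j$ is either $1$ or at least $K$. For fixed $i$, we call an index $l\ne i$ *fast* if it belongs to a pair $\{2j-1,2j\}$ that does not contain $i$ and has $k_j\ge K$. The other indices $l\ne i$ are *slow*.

**Lemma 5.2.** *For every $M$ there is a $K=K(M,n)$ with the following property. If each $k_j$ is $1$ or at least $K$, and there are at most two slow indices, then $\int_{S_i}|\nabla v|^2>M$ for all $v\in\mathcal X_i$.*

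*Proof.* Let $l\in\{2j-1,2j\}$ be fast. The rotation $s_{2j-1}s_{2j}$ of $z_j$ through the angle $\pi/k_j$ changes the sign of the component $v_l$. So the Fourier expansion of $v_l$ in $\arg z_j$ contains only odd multiples of $k_j$, and
$$\int_{S_i}v_l^2\le K^{-2}\int_{S_i}|\nabla v_l|^2 . \tag{5.2}$$

Suppose that the lemma fails. Then there is a sequence of maps of energy at most $M$ for which $K\to\infty$. After passing to a subsequence, $i$ and the set of slow indices are fixed. The reflections $s_l$ with $l$ slow act on $S_i$ as reflections in mutually orthogonal hyperplanes. After a rotation, $S_i$ and these reflections are the same along the sequence. Let $\sigma$ be their product.

A further subsequence converges weakly in $H^1$ and strongly in $L^2$ to a map $v$ with $|v|=1$. By (5.2), only the slow components of $v$ can be nonzero. If there are none, this is a contradiction. Otherwise we may regard $v$ as a map in $H^1(S^{n-1},S^1)$ with $v\circ\sigma=-v$.

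Such a map has a lift $v=e^{\sqrt{-1}\varphi}$ with $\varphi\in H^1$; see [2]. Indeed, if $v=a+\sqrt{-1}\,b$, then $a\,db-b\,da$ is a closed $L^2$ form because $da\wedge db=0$. It is exact because $n-1\ge2$, and a suitable primitive is a lift.

The $H^1$ function $\varphi\circ\sigma-\varphi$ takes its values in $\pi+2\pi\mathbb Z$, so it is a nonzero constant. But its integral is zero, which is a contradiction. $\square$

*Proof of Theorem 1.* Take $M$ from Lemma 5.1 and $K$ from Lemma 5.2, and let all $k_j\ge K$. For any $i$, the only possible slow indices are the partner of $i$ in its pair and, if $n$ is even, the index $n+1$. So there are at most two. By Lemmas 5.1 and 5.2, $u_i\not\equiv0$. The theorem now follows from Proposition 4.3. $\square$

*Proof of Theorem 2.* Constant maps have degree zero, and composition with a reflection of $N$ reverses the sign of the degree. So it suffices to count the positive $d\le x$ that are not products of $m$ integers $\ge K$.

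Count prime factors with multiplicity. Such a $d$ has fewer than $m\lceil\log_2K\rceil$ prime factors in all, and fewer than $m$ prime factors $\ge K$. Thus $d=d_0d_1$, where $d_0$ lies in a finite set depending only on $K$ and $m$, and $d_1$ has at most $m-1$ prime factors. By Landau's theorem [11, Theorem 437], the number of integers up to $x$ with exactly $j\ge1$ prime factors is $O\bigl(x(\log\log x)^{j-1}/\log x\bigr)$. The estimate follows. $\square$

## §6. Ellipsoids

In this section $g$ is round and $h=\sum_l a_l^2\,dy_l^2$ with $a_1\le\dots\le a_{n+1}$. The map $y\mapsto(a_ly_l)$ is an isometry from $N$ onto the ellipsoid with these semi-axes. We first prove a version of Lemma 5.1 with an explicit constant.

**Lemma 6.1.** *Suppose that $u_i\equiv0$ and that every $v\in\mathcal X_i$ satisfies*
$$\frac1{|S^{n-1}|}\int_{S_i}\sum_l a_l^2|\nabla v_l|^2\ge\Lambda . \tag{6.1}$$
*Then $\Lambda\le a_i^2(n-2)^2/4$.*

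*Proof.* Let $\psi$ be a radial test function, and let $e_i$ be the $i$-th basis vector. The maps $\sqrt{1-s^2\psi^2}\,u+s\psi e_i$ lie in $\mathcal X$ for small $s$. The terms of order $s^2$ in their energy give
$$a_i^2\int|\nabla\psi|^2\ \ge\ \int\sum_l a_l^2\,\nabla u_l\cdot\nabla(\psi^2u_l)\ =\ \int\psi^2|du|_{g,h}^2-\frac12\int F\,\Delta(\psi^2),$$
where $F=\sum_l a_l^2u_l^2$ is bounded.

Choose $\chi\in C_c^\infty(-2,-1)$ with $\int\chi^2=1$. Let $\psi=r^{(2-n)/2}\chi(L^{-1}\log r)$, where $r$ is the distance to $\xi_i$. As $L\to\infty$,
$$\int|\nabla\psi|^2=|S^{n-1}|\,\frac{(n-2)^2}{4}\,L+O(1).$$
Applying (6.1) to the slices $v_r$ gives
$$\int\psi^2|du|^2_{g,h}\ge|S^{n-1}|\,\Lambda L+O(1).$$
Since $r^{2-n}$ is harmonic in $\mathbb R^n\setminus\{0\}$, we have $|\Delta(\psi^2)|\le C(L^{-1}r^{-n}+r^{2-n})$ on the support of $\psi$. Hence $\int|\Delta(\psi^2)|=O(1)$. Now divide by $L$ and let $L\to\infty$. $\square$

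*Proof of Theorem 3.* Here $m=2$. Take $k_1=k=|d|$ and $k_2=1$. By Proposition 4.3, it suffices to show that no $u_i$ vanishes identically.

*The case $i\in\{1,2\}$.* Let $v\in\mathcal X_i$. The reflection $s_{3-i}$ fixes an equator $S^{n-2}$ of $S_i$. On this equator both $v_1$ and $v_2$ have trace zero. So the trace of $w=(v_3,\dots,v_{n+1})$ has length one. Each component of this trace is odd under a reflection and therefore has mean zero.

By the Dirichlet principle, the energy of $w$ on each of the two hemispheres is at least $\lambda|S^{n-2}|$, where $\lambda$ is the first nonzero Steklov eigenvalue of the hemisphere. The corresponding eigenfunctions are the products of a first spherical harmonic on $S^{n-2}$ with
$$\sin^{2-n}\!\phi\int_0^\phi\sin^{n-2}\!s\,ds,$$
where $\phi$ is the distance from the pole. Hence
$$\lambda=\Bigl(\int_0^{\pi/2}\sin^{n-2}\!s\,ds\Bigr)^{-1}=\frac{2|S^{n-2}|}{|S^{n-1}|}.$$
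As $a_l\ge a_i$ for $l\ge3$, (6.1) holds with $\Lambda=a_i^2\lambda^2$. For $n=3$ we have $\lambda^2=1>1/4$, and for $n=4$ we have $\lambda^2=16/\pi^2>1$. By Lemma 6.1, $u_i\not\equiv0$, whatever the value of $k$.

*The case $n=4$, $i\ge3$.* For $k$ large, the indices $1$ and $2$ are fast and exactly two indices are slow. By Lemmas 5.1 and 5.2, $u_i\not\equiv0$. This proves (b).

*The case $n=3$, $i\ge3$.* Now $v\in\mathcal X_i$ is an $H^1$ map between two-spheres. Convolve $v$ with a rotationally symmetric kernel and normalize. In dimension two this gives smooth maps that converge to $v$ in $H^1$ [15], and these maps are equivariant. For a lower bound on the energy we may therefore assume that $v$ is smooth.

The mirrors of the group generated by the three reflections $s_l$, $l\ne i$, cut $S_i$ into $8k$ triangles. On each triangle, the map $(|v_l|)_{l\ne i}$ takes its values in the closed positive octant and sends the three sides into the three corresponding sides. It is therefore onto, so the integral of $|\operatorname{Jac}v|$ over the triangle is at least $\pi/2$. Consequently
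$$\int_{S_i}|\nabla v|^2\ge2\int_{S_i}|\operatorname{Jac}v|\ge8\pi k .$$
Thus (6.1) holds with $\Lambda=2ka_1^2$. If $k>a_4^2/(8a_1^2)$, then $\Lambda>a_i^2/4$, and $u_i\not\equiv0$ by Lemma 6.1. This proves (a). $\square$
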